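\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Va}{\mathcal{V}}
\newcommand{\Hc}{\dot H^{-1/2}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Quadratic NLS with potential in 3D]{Critical scattering and blow-up for quadratic NLS with potential in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $i\partial_tu+\Delta u=Vu+\alpha u^2+\beta\bar u^2+\gamma|u|^2$ in three dimensions. When $\gamma=0$ we prove global existence and scattering to free waves for small data in the critical space $\dot H^{-1/2}$. The potential may be large, complex and time-dependent, and needs no regularity. It only has to lie in a scale-invariant class and to have local decay at the linear level. The Sobolev index of the data and the decay of the potential are both optimal. For the nonlinearity $|u|^2$ we prove the opposite: every nonzero solution with data in $L^1\cap L^2$ blows up in finite time, for $V=0$ and for short-range real potentials without eigenvalues or resonances.
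\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Presentation of the equation}
This article is about the long time behavior of
\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu+\Delta u=Vu+\alpha u^2+\beta\bar u^2+\gamma|u|^2,\\
u(0)=u_0,
\end{cases}
\end{equation}
on $[0,\infty)\times\R^3$. The potential $V(t,x)$ and the constants $\alpha,\beta,\gamma$ are complex. Equations of this shape appear when a dispersive equation is expanded to second order around a special solution. The scaling $(u,V)\mapsto L^2(u,V)(L^2t,Lx)$ preserves the $\Hc$ norm of the data and the decay rate $|x|^{-2}$ of the potential.

In dimension three the power $2$ is the Strauss exponent \cite{S}, so the structure of the nonlinearity matters. For $V=0$ and $\gamma=0$, small smooth localized data scatter, by work of Hayashi and Naumkin \cite{HN} and of Germain, Masmoudi and Shatah \cite{GMS}. Recently Bejenaru, Borges and Chan \cite{BBC} proved this for all small data in $\Hc$, using trilinear restriction estimates.

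With a potential, the results we know of need smooth and localized data. Germain, Hani and Walsh \cite{GHW} treated $\bar u^2$ with a time-independent potential. The resonant nonlinearity $u^2$ was first handled by L\'eger \cite{L}. He assumes that $\langle x\rangle^3V$ is small in $L^\infty_tH^{10}_x$, that $\langle x\rangle^3\partial_tV$ is small in $L^1_tH^{10}_x$, and that the data is small in $H^{10}$ and in a weighted norm. His solutions scatter after a correction depending on $V$. Pusateri and Soffer \cite{PS} then allowed large potentials which are real, time-independent, very smooth, rapidly decaying, and free of eigenvalues and resonances. Their data lies in $H^{2000}$ and carries two weights.

Much less is known about $|u|^2$, even for $V=0$. Ginibre and Hayashi \cite{GH} proved almost global existence, and Wang \cite{W} obtained global solutions when the nonlinearity carries a small derivative at low frequencies. Ikeda and Inui \cite{II} found blow-up for slowly decaying data with a sign, and Miyazaki and Sobajima \cite{MS} ruled out scattering states below the Strauss exponent. Whether small localized solutions are global is listed as open in \cite{PS} and \cite{BBC}.

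\subsection{Main difficulties}

\subsubsection{The potential}
Here is a special case of our first result; the full statement is in Section \ref{sec:main}.

\begin{theorem}
Let $\gamma=0$ and $|V(t,x)|\le W(|x|)$, where $W$ is nonincreasing and $\int_0^\infty rW(r)\,dr<1$. Then data that is small in $\Hc$ gives a global solution of \eqref{NLS}, which scatters to a free wave.
\end{theorem}

Such a potential cannot be differentiated, so neither the integrations by parts in time of \cite{L} nor the distorted Fourier transform of \cite{GHW,PS} is available. Local smoothing does control the contribution of $Vu$, but only in the space of profiles with finite $2$-variation in $\Hc$. It does not give square summability of the $2$-variations of the dyadic pieces. For instance, the source $T^{-1/2}\one_{[0,T]}(t)e^{-|x|^2}$ produces about $\log T$ pieces of size one. In addition, local smoothing for the nonlinear term asks for slightly more than finite $2$-variation.

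\subsubsection{The resonances}
We therefore need a bilinear estimate with room on both sides: inputs of finite $p$-variation with $p>2$, and an output of finite $q$-variation with $q<2$. The obstacle is the interaction of two waves with orthogonal frequencies, which is resonant. The trilinear estimate of \cite{BBC} for this interaction is stated in $2$-variation norms. We prove the estimate we need directly, without multilinear restriction theory.

\subsection{Outline of the proof}
The square of the $L^2$ norm of a Duhamel integral is a double integral over times $t,s$. For two resonant waves, we show that the part $|t-s|\sim R$ decays like a negative power of $R$. Transversality alone, as in the convolution estimates of \cite{BCW,BHT}, gives no decay. The gain comes from an oscillatory integral in the two directions orthogonal to the exchanged frequency. We then trade part of this gain for room in the variation exponents. The potential is added by Kato's smoothing method \cite{K}.

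The mechanism for $|u|^2$ is a feedback between scales. The quantity $\rho^{-1}\int_0^{\rho^2}\int_{|x|<\rho}|u|^2$ dominates the squared critical norm of the radiation emitted at all smaller scales. Since $|u|^2$ has a sign, the same quantity also forces new radiation at scale $\rho$. We show that a global solution therefore cannot radiate at all, and then that it vanishes. The sign is exploited by testing against a linear solution with positive real part, an idea familiar from the critical wave equation \cite{YZ,Z}.

\subsection{Organization of the paper}
The results are stated in Section \ref{sec:main}. In Section \ref{sec:prelim} we reduce the scattering theorem to a bilinear estimate, which is proved in Sections \ref{sec:res} and \ref{sec:multi}. Section \ref{sec:pot} deals with large potentials, Section \ref{sec:blow} with blow-up, and Section \ref{sec:opt} with optimality.

\section{Main results}\label{sec:main}

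\subsection{Notations}
We write $\langle f,g\rangle=\int f\bar g$. For $N\in2^{\mathbb Z}$, $P_N$ is a Littlewood--Paley projection to $N/2\le|\xi|\le2N$. The \emph{profile} of $u$ is $\tilde u(t)=e^{-it\Delta}u(t)$, and
\[
\D F(t)=-i\int_0^te^{i(t-s)\Delta}F(s)\,ds .
\]
For $\im z\ge0$, $R_0(z)$ is the operator with kernel $e^{i\sqrt z|x-y|}/(4\pi|x-y|)$, where $\im\sqrt z\ge0$. For $H=L^2$ or $\Hc$ we use the variation norms of \cite{KT,HHK},
\[
\|u\|_{\Va^pH}=\sup_t\|\tilde u(t)\|_H+\sup_{t_0<\dots<t_K}\Big(\sum_k\|\tilde u(t_{k+1})-\tilde u(t_k)\|_H^p\Big)^{1/p}.
\]
Local decay and sources are measured by
\[
\|u\|_\M=\sup_{x_0,r}r^{-1/2}\|u\|_{L^2([0,\infty)\times B(x_0,r))},\qquad\|F\|_\N=\|F\|_{L^1_xL^2_t}.
\]
Solutions are sought in the Banach space
\[
X=\big\{u\in C([0,\infty);\Hc):\ \|u\|_X=\|u\|_{\Va^2\Hc}+\|u\|_\M<\infty\big\}.
\]
Elements of $X$ are locally square integrable, so \eqref{NLS} makes sense in distributions. Their profiles converge in $\Hc$ as $t\to\infty$, because they have finite $2$-variation. We call the limit $u_+$.

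The space $\Y$ of potentials is defined by the scale-invariant norm
\[
\|V\|_\Y=\inf\Big\{\sum_jc_jr_j^2:\ |V(t,x)|\le\sum_jc_j\one_{B(x_j,r_j)}(x)\Big\},
\]
where $c_j\ge0$ and the balls are arbitrary. If $|V|\le W(|x|)$ with $W$ nonincreasing, then $\|V\|_\Y\lesssim\int_0^\infty rW\,dr$. We will see that $V\D$ is bounded on $\N$ for $V\in\Y$. We call $V\in\Y$ \emph{admissible} if $I-V\D$ is invertible on $\N$. This means that the linear equation $z=\D(Vz+F)$ is uniquely solvable in $\M$ for each $F\in\N$, which is a local decay property.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $\gamma=0$ and let $V$ be admissible. There are $\varepsilon,C>0$ such that, whenever $\|u_0\|_{\Hc}\le\varepsilon$, equation \eqref{NLS} has a unique solution with $\|u\|_X\le C\varepsilon$. It is a Lipschitz function of $u_0$, and
\[
\|u\|_X\le C\|u_0\|_{\Hc},\qquad\lim_{t\to\infty}\|u(t)-e^{it\Delta}u_+\|_{\Hc}=0 .
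\]
The constants depend only on $\alpha$, $\beta$, $\|V\|_\Y$ and the norm of $(I-V\D)^{-1}$.

If moreover $u_0\in\dot H^{m-1/2}$ and $\partial_x^\kappa V\in\Y$ for $|\kappa|\le m$, then $\partial_x^\kappa u\in X$ for $|\kappa|\le m$. In that case $u$ is bounded and scatters in $\dot H^s$ for $-\frac12\le s\le m-\frac12$.
\end{theorem}

\begin{theorem}\label{thm:adm}
The admissible potentials form an open subset of $\Y$. A potential $V\in\Y$ is admissible in each of the following cases.
\begin{enumerate}
\item[(i)] $|V(t,x)|\le V^*(x)$ with $\displaystyle\sup_y\int\frac{V^*(x)}{4\pi|x-y|}\,dx<1$.
\item[(ii)] $V=V(x)$, and for no $z$ with $\im z\ge0$ does $\psi+R_0(z)V\psi=0$ have a nonzero solution with $V\psi\in L^1$.
\item[(iii)] $\|\one_{t\ge T}(V-V_\infty)\|_\Y\to0$ as $T\to\infty$, for some admissible $V_\infty$.
\end{enumerate}
\end{theorem}

For $V^*=W(|x|)$ the supremum in (i) is $\int_0^\infty rW\,dr$. For real $V=O(\langle x\rangle^{-2-\delta})$, condition (ii) holds when $-\Delta+V$ has no eigenvalue and no resonance at zero, since resonances at positive energy are then excluded \cite{A}.

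\begin{remark}
The potentials of \cite{L} satisfy (i), and those of \cite{PS} satisfy (ii). The data in both papers is small in $\Hc$. By (iii), the smallness of $V$ in \cite{L} can be replaced by the spectral condition (ii) on $\lim_{t\to\infty}V(t)$. No correction is needed in the scattering statement. For $V=0$, Theorem \ref{thm:main} gives a different proof of the scattering theorem of \cite{BBC}. On the other hand, we do not recover the weighted bounds and pointwise decay rates of \cite{L,PS}, which cannot hold for general data in $\Hc$.
\end{remark}

It is natural to hope that the condition $\gamma=0$ can be dropped, at least for small localized data. It cannot.

\begin{theorem}\label{thm:blow}
Let $\alpha=\beta=0$ and $\gamma\neq0$. Let $V=V(x)$ be real with $|V|\lesssim\langle x\rangle^{-3-\delta}$ for some $\delta>0$, and assume that $-\Delta+V$ has no eigenvalue and no resonance at zero; $V=0$ is allowed. For every nonzero $u_0\in L^1\cap L^2$, the maximal solution of \eqref{NLS} in $C_tL^2_x\cap L^4_{t,\mathrm{loc}}L^3_x$ has a finite lifespan $T$, and $\|u(t)\|_{L^2}\to\infty$ as $t\to T$.
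\end{theorem}

The last result shows in what sense the hypotheses of Theorem \ref{thm:main} are optimal.

\begin{theorem}\label{thm:opt}
\begin{enumerate}
\item[(i)] Let $V=0$ and $(\alpha,\beta,\gamma)=(1,0,0)$. There are Schwartz data whose $H^2$ solution blows up in finite time. They can be taken arbitrarily small in any given $H^m$, or in any given $\dot H^s$ with $s>-\frac32$ and $s\ne-\frac12$.
\item[(ii)] Let $\gamma=0$ and let $W\ge0$ satisfy $\int_0^\infty rW\,dr=\infty$. For every $C$ there are a bounded, compactly supported $V$ with $|V|\le W(|x|)$, and arbitrarily small data, for which $\sup_t\|u(t)\|_{\Hc}>C\|u_0\|_{\Hc}$.
\item[(iii)] Let $\gamma\ne0$, with $\alpha,\beta$ and $V\in\Y$ arbitrary. Then every solution $u\in X$ of \eqref{NLS} has $u_+=0$.
\end{enumerate}
\end{theorem}

In (ii) one may replace $W$ by any small multiple of itself. So uniform bounds fail for $|V|\le\delta\langle x\rangle^{-2}$, however small $\delta$ is. In (iii) one cannot expect blow-up in general, since the nonlinearity $u\re u$ conserves mass.

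\section{Preliminaries}\label{sec:prelim}

\subsection{Technical results}

\begin{lemma}\label{lem:lin}
We have
\[
\|e^{it\Delta}f\|_X\lesssim\|f\|_{\Hc},\qquad\|\D F\|_X\lesssim\|F\|_\N,\qquad\|Vu\|_\N\lesssim\|V\|_\Y\|u\|_\M,
\]
and
\begin{equation}\label{kernel}
\|\D F(\cdot,x)\|_{L^2_t}\le\int\frac{\|F(\cdot,y)\|_{L^2_t}}{4\pi|x-y|}\,dy .
\end{equation}
\end{lemma}

\begin{proof}
The first bound is the local smoothing estimate \cite{KPV}. The third is the Cauchy--Schwarz inequality on each ball.

For $\im z>0$, the Laplace transform $\int_0^\infty e^{izt}(\cdot)\,dt$ turns $\D$ into $-R_0(z)$. The inequalities of Plancherel and Minkowski give \eqref{kernel} in the limit $\im z\to0$. Since $\||x-y|^{-1}\|_{L^2_x(B(x_0,r))}\lesssim r^{1/2}$, we get $\|\D F\|_\M\lesssim\|F\|_\N$.

Polar coordinates in $\xi$ and Plancherel's theorem in $t$ give $\sup_x\|e^{it\Delta}g(x)\|_{L^2_t}\lesssim\|g\|_{\dot H^{1/2}}$. By duality, $\|\int_Ie^{-it\Delta}F\,dt\|_{\Hc}\lesssim\|\one_IF\|_\N$ for every interval $I$. So $\D F$ is continuous. Its $2$-variation is bounded because $\sum_k\|\one_{I_k}F\|_\N^2\le\|F\|_\N^2$ for disjoint intervals.
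\end{proof}

The next lemma collects standard product estimates; \eqref{bil} is due to Bourgain \cite{Bo}. We write $x=(x_1,x')$.

\begin{lemma}
Let $\phi=e^{it\Delta}f$ and $\psi=e^{it\Delta}g$ with $\|f\|_{L^2},\|g\|_{L^2}\le1$. If $|\xi_1-\eta_1|\ge d$ for $\xi\in\operatorname{supp}\hat f$ and $\eta\in\operatorname{supp}\hat g$, then
\begin{equation}\label{oneD}
\sup_{h\in\R}\iint\|\phi(t,x_1,\cdot)\|_{L^2_{x'}}^2\|\psi(t,x_1+h,\cdot)\|_{L^2_{x'}}^2\,dx_1dt\lesssim d^{-1}.
\end{equation}
If $\hat f$ is supported in a ball of radius $O(1)$, and the two supports are at distance $d\ge0$, then
\begin{equation}\label{bil}
\|\phi\psi\|_{L^2_{t,x}}\lesssim\langle d\rangle^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
By Plancherel's theorem in $x'$, \eqref{oneD} is a one-dimensional estimate. It holds because the map $(\xi_1,\eta_1)\mapsto(\xi_1+\eta_1,\xi_1^2+\eta_1^2)$ is at most two-to-one and has Jacobian $2|\xi_1-\eta_1|$.

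For \eqref{bil}, Galilean invariance lets us center the ball at the origin. For $d\lesssim1$ use the Strichartz and Bernstein inequalities to put $\phi$ in $L^4_tL^6_x$ and $\psi$ in $L^4_tL^3_x$. For large $d$, split $\hat g$ according to the largest coordinate of $\eta$, and use \eqref{oneD} with Bernstein's inequality in the other two variables.
\end{proof}

A \emph{$K$-step wave} in $H$ is a function $\sum_{k=1}^K\one_{I_k}(t)e^{it\Delta}f_k$, where the $I_k$ are disjoint intervals and $\|f_k\|_H\le1$. Unless stated otherwise, $H=L^2$. If $u_j$ is a $K_j$-step wave, the $L^{8/3}_tL^4_x$ Strichartz estimate gives
\begin{equation}\label{str}
\|u_1u_2\|_{L^{4/3}_tL^2_x}\lesssim(K_1K_2)^{3/8}.
\end{equation}
The following decomposition is from \cite{KT,HHK}.

\begin{lemma}\label{lem:step}
Let $u$ be continuous with $\|u\|_{\Va^pH}\le1$. Then $u=3\sum_{n\ge0}2^{-n}u_n$ uniformly in $t$, where $u_n$ is a step wave in $H$ with $O(2^{pn})$ steps and no new frequencies. Consequently, for continuous $u$ and $q<2<p$,
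\begin{equation}\label{emb}
\|u\|_\M\lesssim\|u\|_{\Va^q\Hc},\qquad\Big(\sum_N\|P_Nu\|^p_{\Va^p\Hc}\Big)^{1/p}\lesssim\|u\|_{\Va^2\Hc}.
\end{equation}
\end{lemma}

\begin{proof}
Define $v_n$ by freezing the profile of $u$, and resetting it each time it has moved by $2^{-n}$. There are at most $2^{pn}$ resets, and $\|u-v_n\|_H\le2^{-n}$. Take $u_n=2^n(v_n-v_{n-1})/3$ with $v_{-1}=0$.

For a $K$-step wave in $\Hc$, the two left-hand sides in \eqref{emb} are $O(K^{1/2})$ and $O(K^{1/p})$. Here we use Lemma \ref{lem:lin} and the inclusion $\ell^2\subset\ell^p$. Finally, $\sum2^{-n}2^{qn/2}$ and $\sum2^{-n}2^{2n/p}$ converge.
\end{proof}

\subsection{The fixed point argument}
Sections \ref{sec:res} and \ref{sec:multi} are devoted to the following estimate.

\begin{proposition}\label{prop:bil}
There is $q<2$ with the following property. For $u,v\in X$, the problem $i\partial_tz+\Delta z=uv$, $z(0)=0$, has a solution $z=\D(uv)\in C([0,\infty);\Hc)$, and
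\[
\|\D(uv)\|_X\lesssim\|\D(uv)\|_{\Va^q\Hc}\lesssim\|u\|_X\|v\|_X .
\]
The same holds with $\bar u\bar v$ in place of $uv$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:lin}, the operator $\mathcal L=I+\D(I-V\D)^{-1}V$ is bounded on $X$, and it is the inverse of $I-\D V$. For $u\in X$, equation \eqref{NLS} is therefore equivalent to
\begin{equation}\label{fix}
u=\mathcal L\big(e^{it\Delta}u_0+\D(\alpha u^2+\beta\bar u^2)\big).
\end{equation}
By Proposition \ref{prop:bil}, the right-hand side is a contraction on a ball of radius $C\varepsilon$ in $X$ if $\varepsilon$ is small. This gives existence, uniqueness, the bound and the Lipschitz dependence. Scattering holds for every element of $X$.

For the last assertion we use induction. Suppose that the derivatives of $u$ up to order $|\kappa|<m$ are in $X$, and let $z\in X$ be a difference quotient of $\partial_x^\kappa u$. In the equation for $z$, the unknown appears only in $Vz$ and in products of $z$ or $\bar z$ with translates of $u$ or $\bar u$. The remaining terms are bounded uniformly in the increment, by the induction hypothesis, Lemma \ref{lem:lin} and Proposition \ref{prop:bil}. Applying $\mathcal L$ gives $\|z\|_X\le C'+\frac12\|z\|_X$. Hence the next derivative has finite $X$ norm. Its profile has one-sided limits and is continuous in the sense of distributions, so it is continuous.
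\end{proof}

\section{Estimating resonant interactions}\label{sec:res}

Fix $N\ge1$ and unit vectors $\omega_1,\omega_2$ with $|\omega_1\cdot\omega_2|\le\frac1{10}$. Set
\begin{equation}\label{sectors}
\begin{aligned}
\Omega_1&=\big\{\tfrac12\le|\xi|\le2,\ \big|\tfrac{\xi}{|\xi|}-\omega_1\big|\le\tfrac1{100}\big\},\\
\Omega_2&=\big\{\tfrac N2\le|\eta|\le2N,\ \big|\tfrac{\eta}{|\eta|}-\omega_2\big|\le\tfrac1{100}\big\},
\end{aligned}
\end{equation}
and let $\Omega_j^*$ be the open $\frac1{50}$-neighborhood of $\Omega_j$. Choose coordinates with $\omega_2=e_1$. Then
\[
\eta_1-\xi_1\ge N/4\ \text{ on }\Omega_1\times\Omega_2,\qquad|\xi|\le3,\ \ |\xi\times\eta|\gtrsim1\ \text{ on }\Omega_1^*\times\Omega_2^* .
\]
In this section time ranges over $\R$, and constants do not depend on $N$.

\begin{proposition}\label{prop:res}
Let $u_j$ be $K_j$-step waves with bounded time support, and let $\K=K_1K_2K_3$. If $u_1$ and $u_2$ have frequencies in $\Omega_1$ and $\Omega_2$, then
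\[
\Big|\iint u_1u_2\bar u_3\,dxdt\Big|\lesssim N^{-1/200}\,\K^{79/160}.
\]
\end{proposition}

What matters is that $79/160<1/2$. Fix $\varphi\in C_c^\infty(\frac12,2)$ with $\sum_{R\in2^{\mathbb Z}}\varphi(\lambda/R)=1$ for $\lambda>0$, and define
\[
\Gamma_R(F,F')=\iint\varphi\Big(\frac{t-s}R\Big)\big\langle e^{-it\Delta}F(t),e^{-is\Delta}F'(s)\big\rangle\,dtds .
\]
Young's inequality gives
\begin{equation}\label{crude}
|\Gamma_R(F,F')|\lesssim\min\big(R\|F\|_{L^2_{t,x}}\|F'\|_{L^2_{t,x}},\ R^{1/2}\|F\|_{L^{4/3}_tL^2_x}\|F'\|_{L^{4/3}_tL^2_x}\big).
\end{equation}

\subsection{Free waves}
Let $m_R(\mu)=\int\varphi(\lambda/R)e^{2i\lambda\mu}d\lambda$, so that $\|m_R\|_{L^1}\lesssim1$.

\begin{lemma}\label{lem:mellin}
For $\kappa\in\R$, the operator $T$ on $L^2(\R^2)$ with kernel $m_R(\kappa+x\cdot y)$ has norm $O(\langle R\kappa\rangle^{-1/2})$.
\end{lemma}

\begin{proof}
We have $Th(x)=\int\varphi(\lambda/R)e^{2i\lambda\kappa}\hat h(-2\lambda x)\,d\lambda$. For $\omega\in S^1$ put $H_\omega(s)=e^s\hat h(-2e^s\omega)$. Then $\iint|H_\omega|^2dsd\omega=c\|h\|_{L^2}^2$, and
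\[
e^sTh(e^s\omega)=\int\varphi(\lambda/R)e^{2i\lambda\kappa}H_\omega(s+\log\lambda)\frac{d\lambda}\lambda .
\]
This is a convolution in $s$. Its multiplier at frequency $\tau$ has the same modulus as $\int\varphi(\lambda)e^{i(2R\kappa\lambda+\tau\log\lambda)}d\lambda/\lambda$. If $|\tau|\le R|\kappa|/2$, the first derivative of the phase is monotone and has modulus at least $R|\kappa|$. Otherwise the second derivative has modulus at least $R|\kappa|/8$. Van der Corput's lemma concludes the proof.
\end{proof}

\begin{lemma}\label{lem:free}
Let $f,f',g,g'$ be unit vectors in $L^2$, with $f,f'$ having frequencies in $\Omega_1^*$ and $g,g'$ in $\Omega_2^*$. For $\sigma,\sigma'\in\R$ let
\[
F=e^{2i\sigma t}\,e^{it\Delta}f\cdot e^{it\Delta}g,\qquad F'=e^{2i\sigma't}\,e^{it\Delta}f'\cdot e^{it\Delta}g'.
\]
Then $|\Gamma_R(F,F')|\lesssim R^{-1/12}$ for $R\ge1$, uniformly in $\sigma,\sigma'$.
\end{lemma}

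\begin{proof}
By \eqref{bil} and \eqref{crude} we may assume that the Fourier transforms are in $C_c^\infty(\Omega_j^*)$. Write $\xi'=\xi+a$ and $\eta'=\eta-a$, and set $\mu=\sigma+\xi\cdot\eta$ and $\mu'=\sigma'+\xi'\cdot\eta'$. Then
\[
\Gamma_R(F,F')=c\int m_R(\mu)\,\delta(\mu-\mu')\,\hat f(\xi)\overline{\hat{f'}(\xi')}\;\hat g(\eta)\overline{\hat{g'}(\eta')}\,d\xi\,d\eta\,da,
\]
and $|a|\le6$ on the support. Let $\xi_\parallel,\eta_\parallel\in\R$ be the components along $a$, and $\xi_\perp,\eta_\perp$ the orthogonal parts. With $\kappa=\sigma+\xi_\parallel\eta_\parallel$ we have
\[
\mu=\kappa+\xi_\perp\cdot\eta_\perp,\qquad\mu-\mu'=\sigma-\sigma'-|a|(\eta_\parallel-\xi_\parallel-|a|).
\]
Let $\epsilon=R^{-1/12}$ and consider the sets
\[
Z_1=\{|a|\le\epsilon\},\quad Z_2=\{|\sigma+\xi\cdot a|\le\epsilon^4\},\quad Z_3=\{|\kappa|\le\epsilon^8\}\setminus Z_2 .
\]
They are defined in terms of $a,\xi_\parallel,\eta_\parallel$ only.

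\smallskip\noindent\underline{Case 1: outside $Z_1\cup Z_2\cup Z_3$.}
Fix $a$. The delta function makes $\eta_\parallel$ a translate of $\xi_\parallel$ and contributes a factor $|a|^{-1}\le\epsilon^{-1}$. Apply Lemma \ref{lem:mellin} in $(\xi_\perp,\eta_\perp)$, then the Cauchy--Schwarz inequality in $\xi_\parallel$. We obtain the bound
\[
\epsilon^{-1}(R\epsilon^8)^{-1/2}\int\|\hat f\,\hat{f'}(\cdot+a)\|_{L^2}\|\hat g\,\hat{g'}(\cdot-a)\|_{L^2}\,da\lesssim\epsilon,
\]
where we used the Cauchy--Schwarz inequality once more, in $a$.

\smallskip\noindent\underline{Case 2: on $Z_j$.}
Take absolute values. By the Cauchy--Schwarz inequality the contribution is $O((A_jB_j)^{1/2})$, where
\[
A_j=\int_{Z_j}|m_R(\mu)|\delta(\mu-\mu')|\hat f(\xi)\hat{g'}(\eta')|^2,\qquad B_j=\int_{Z_j}|m_R(\mu)|\delta(\mu-\mu')|\hat{f'}(\xi')\hat g(\eta)|^2,
\]
both restricted to $|a|\le6$.

In $A_j$ we freeze $\xi$ and $\eta'$. Then $\mu$ and $\mu'$ are affine in $a$, with gradients $\xi$ and $\eta'$, and $|\xi\times\eta'|\gtrsim1$. Take $\mu,\mu'$ as two of the coordinates of $a$. Since $\|m_R\|_{L^1}\lesssim1$, we see that $A_j$ is bounded by a constant times the largest length of $Z_j\cap\{|a|\le6\}$ on a line along which $\xi\cdot a$ and $\eta'\cdot a$ are constant. In $B_j$ we freeze $\xi'$ and $\eta$, and get the same bound with lines along which $\xi'\cdot a$ and $\eta\cdot a$ are constant.

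In particular $A_j,B_j\lesssim1$ and $A_1,B_1\lesssim\epsilon$. On the lines of $B_2$,
\[
\sigma+\xi\cdot a=\mathrm{const}-|a|^2 .
\]
On the lines of $A_3$, the quantity $\sigma+\xi\cdot a$ is a constant of modulus greater than $\epsilon^4$, and
\[
|a|^2\kappa=(\sigma+\xi\cdot a)|a|^2+(\xi\cdot a)(\eta'\cdot a).
\]
In both cases $|a|^2$ is confined to an interval of length $O(\epsilon^4)$, so $a$ is confined to a subset of the line of length $O(\epsilon^2)$. Hence $B_2,A_3\lesssim\epsilon^2$, and each $Z_j$ contributes $O(\epsilon)$.
\end{proof}

\subsection{One time interval}

\begin{lemma}\label{lem:local}
Let $R\ge1$. Suppose that $u,u'$ have frequencies in $\Omega_1^*$, that $v,v'$ have frequencies in $\Omega_2^*$, and that all four vanish outside a time interval of length $3R$. If their $\Va^2L^2$ norms are at most $1$, then $|\Gamma_R(uv,u'v')|\lesssim R^{-1/13}$.
\end{lemma}

\begin{proof}
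Write $u=\int e^{i\sigma t}e^{it\Delta}f_\sigma\,d\sigma$, using the Fourier transform in time of the profile. The $\Va^2$ bound implies $\|\tilde u(\cdot+s)-\tilde u\|_{L^2_{t,x}}^2\le|s|$, and also $\|u\|_{L^2_{t,x}}^2\lesssim R$. By Plancherel's theorem, $\int_{|\sigma|>M}\|f_\sigma\|_{L^2}^2d\sigma\lesssim M^{-1}$ and $\int\|f_\sigma\|_{L^2}^2d\sigma\lesssim R$.

Let $u^\flat$ be the part of $u$ with $|\sigma|\le R^4$. The Cauchy--Schwarz inequality on dyadic blocks gives
\[
\int_{|\sigma|\le R^4}\|f_\sigma\|_{L^2}\,d\sigma\lesssim\log2R,\qquad\|u-u^\flat\|_{L^2_{t,x}}\lesssim R^{-2}.
\]
Do the same for $u',v,v'$. Lemma \ref{lem:free} and superposition yield
\[
|\Gamma_R(u^\flat v^\flat,u'^\flat v'^\flat)|\lesssim R^{-1/12}\log^42R .
\]
Bernstein's inequality on $\Omega_1^*$ gives $\|uv\|_{L^2_{t,x}}\lesssim R^{1/2}$ and $\|uv-u^\flat v^\flat\|_{L^2_{t,x}}\lesssim R^{-2}\log2R$, and likewise for $u'v'$. By \eqref{crude} the remaining terms are $O(R^{-1/2}\log2R)$.
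\end{proof}

\subsection{Summation in time}

\begin{lemma}\label{lem:sum}
Let $F=u_1u_2$, with $u_1,u_2$ as in Proposition \ref{prop:res}. For disjoint intervals $I_l$ and $R\ge1$,
\[
\sum_l|\Gamma_R(\one_{I_l}F,\one_{I_l}F)|\lesssim R^{-1/20}K_1K_2 .
\]
\end{lemma}

\begin{proof}
If $t\in[nR,(n+1)R)$, then in $\Gamma_R$ both $t$ and $s$ lie in $J_n=[(n-2)R,(n+1)R)$. An interval $I_l$ contributes to this part only if $|I_l\cap J_n|\ge R/2$, which happens for at most six values of $l$. So it suffices to bound
\[
\sum_n\ \sup_{I,I'\subset J_n}|\Gamma_R(\one_IF,\one_{I'}F)|,
\]
where $I,I'$ are intervals.

Let $\chi$ be a real Schwartz function on $\R$ with $\int\chi^2=1$ and $\hat\chi$ supported in $[-\frac1{100},\frac1{100}]$. Put $\chi_j(x)=\chi(\frac{x_1}{NR}-j)$. By Poisson summation $\sum_j\chi_j^2=1$, so
\[
\Gamma_R(\one_IF,\one_{I'}F)=\sum_{j,j'}\Gamma_R(\one_I\chi_j^2F,\one_{I'}\chi_{j'}^2F).
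\]

\noindent\underline{Case 1: $|j-j'|>R^{1/100}$.}
Let $P$ be a smooth cutoff to $|\xi_1|\lesssim N$ with $P\chi_j^2F=\chi_j^2F$. For $|\tau|\le2R$, the $m$-th $\xi_1$-derivative of the symbol of $e^{i\tau\Delta}P$ is $O((NR)^m)$. Commuting $m$ times with $x_1$ gives
\[
\|\chi_{j'}e^{i\tau\Delta}P\chi_j\|_{L^2\to L^2}\lesssim_m\langle j-j'\rangle^{-m}.
\]
For $m$ large, these terms therefore contribute
\[
\lesssim R^{-1}\sum_{n,j}\|\chi_jF\|_{L^2(J_n\times\R^3)}^2\lesssim R^{-1}\|F\|_{L^2_{t,x}}^2\lesssim R^{-1}K_1K_2,
\]
by \eqref{bil}.

\smallskip\noindent\underline{Case 2: $|j-j'|\le R^{1/100}$.}
The function $\chi_ju_i$ has frequencies in $\Omega_i^*$. By Lemma \ref{lem:local}, these terms contribute
\[
\lesssim R^{\frac1{100}-\frac1{13}}\sum_{n,j}E_1(n,j)E_2(n,j),\qquad E_i(n,j)=\sup_{I\subset J_n}\|\one_I\chi_ju_i\|_{\Va^2L^2}^2 .
\]
It remains to show that the sum is $O(K_1K_2)$.

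Let $\phi$ be a free wave and $w_j=\langle\frac{x_1}{NR}-j\rangle^{-2}$. The time derivative of the profile of $\chi_j\phi$ has norm $\|[\Delta,\chi_j]\phi\|_{L^2}$. Hence, for $I\subset J_n$,
\begin{align*}
\|\one_I\chi_j\phi\|_{\Va^2L^2}^2&\lesssim\Big(\int_{J_n}R^{-1}\|\chi_j\phi\|_{L^2}+\|[\Delta,\chi_j]\phi\|_{L^2}\,dt\Big)^2\\
&\lesssim\frac1R\int_{J_n}\!\int w_j\big(|\phi|^2+|N^{-1}\partial_1\phi|^2\big)\,dxdt .
\end{align*}
The steps of $u_i$ have disjoint time supports, so $E_i(n,j)$ is bounded by the sum of these quantities over the $K_i$ free waves that make up $u_i$. Note that $N^{-1}\partial_1\phi$ is again a free wave of bounded norm with the same frequencies. Also $\sum_jw_j(x)w_j(y)\lesssim\langle\frac{x_1-y_1}{NR}\rangle^{-2}$. So $\sum E_1E_2$ is bounded by $O(K_1K_2)$ expressions of the form
\[
R^{-2}\int_{|\tau|\le3R}\iiint\Big\langle\frac{x_1-y_1}{NR}\Big\rangle^{-2}|\phi(t,x)|^2|\psi(t+\tau,y)|^2\,dx\,dy\,dt\,d\tau,
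\]
where $\phi,\psi$ are free waves of bounded norm with frequencies in $\Omega_1,\Omega_2$. By \eqref{oneD}, each of them is $\lesssim R^{-2}\cdot R\cdot NR\cdot N^{-1}=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:res}]
Let $F=u_1u_2$ and let $I_l$ be the intervals of $u_3$. Since $\|\int_Ie^{-it\Delta}F\,dt\|_{L^2}^2=2\re\sum_R\Gamma_R(\one_IF,\one_IF)$, we have
\[
\Big|\iint F\bar u_3\Big|\lesssim\sum_RS_R,\qquad S_R=\sum_{l=1}^{K_3}|\Gamma_R(\one_{I_l}F,\one_{I_l}F)|^{1/2}.
\]
By \eqref{bil}, $\|F\|_{L^2_{t,x}}^2\lesssim K_1K_2/N$. The Cauchy--Schwarz inequality in $l$, with \eqref{crude} and Lemma \ref{lem:sum}, gives
\[
S_R\lesssim\min\big((R/N)^{1/2},R^{-1/40}\big)\,\K^{1/2}.
\]
H\"older's inequality in $l$, with \eqref{crude} and \eqref{str}, gives $S_R\lesssim R^{1/4}\K^{3/8}$. The geometric mean with weights $\frac{19}{20}$ and $\frac1{20}$ is
\[
S_R\lesssim\min\big(R^{1/80}(R/N)^{19/40},\,R^{-9/800}\big)\,\K^{79/160}.
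\]
Sum the first bound over $R\le N^{1/2}$ and the second over $R>N^{1/2}$.
\end{proof}

\section{The multilinear estimates}\label{sec:multi}

\subsection{Step waves}

\begin{proposition}\label{prop:tri}
For $j=1,2,3$, let $u_j$ be a $K_j$-step wave with bounded time support and frequencies in $N_j/2\le|\xi|\le2N_j$. Let $\Lambda$ denote either $\iint u_1u_2\bar u_3$ or $\iint u_1u_2u_3$. Then
\[
|\Lambda|\lesssim\Big(\frac{N_{\min}}{N_{\max}}\Big)^{1/200}\Big(\frac{N_3}{N_1N_2}\Big)^{1/2}\K^{79/160}.
\]
\end{proposition}

\begin{proof}
The estimate is scale invariant. We may assume that $N_1\le N_2$, that $N_{\min}\sim1$, and that the two largest frequencies are comparable, say to $N$.

We first treat nonresonant interactions, by the usual modulation argument \cite{HHK}. The resonance function is $2\xi_1\cdot\xi_2$ for the first form and $|\xi_1|^2+|\xi_2|^2+|\xi_3|^2$ for the second, where $\xi_j$ is the frequency of $u_j$. Suppose that its modulus exceeds $3M\gtrsim1$ on the supports. Let $B$ be such that $\|\widetilde P_{N_i}(\phi_j\phi_k)\|_{L^2_{t,x}}\le B$ whenever $\{i,j,k\}=\{1,2,3\}$. Here $\phi_j$ is any free wave of unit norm at frequency $N_j$, conjugated as in $\Lambda$, and $\widetilde P_{N_i}$ is a fattened projection. We claim that
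\begin{equation}\label{nonres}
|\Lambda|\lesssim\min\big(BM^{-1/2}\K^{1/2},\K^{3/8}\big)\le(BM^{-1/2})^{3/4}\K^{15/32}.
\end{equation}

Let $\theta$ be a Schwartz function with $\int\theta=1$ and $\hat\theta$ supported in $[-1,1]$. Define $u_j^\flat$ by convolving the profile in time with $M\theta(Mt)$. Then $u_j^\flat$ is an average of $K_j$-step waves, and $\|u_j-u_j^\flat\|_{L^r_tL^2_x}\lesssim(K_j/M)^{1/r}$. The form vanishes on $(u_1^\flat,u_2^\flat,u_3^\flat)$. So $\Lambda$ is a sum of three terms, each with one factor $u_i-u_i^\flat$ and two factors which are averages of step waves. Taking $r=2$ and using $B$ on each pair of steps gives the first bound in \eqref{nonres}. Taking $r=4$ and using \eqref{str} gives the second.

Next we estimate $B$. If $\phi_j$ or $\phi_k$ has the lowest frequency, \eqref{bil} gives $O(N^{-1/2})$. Otherwise $N_i\sim1$. Split both factors into unit cubes in frequency. Each cube interacts with $O(1)$ others, so \eqref{bil} and the Cauchy--Schwarz inequality give $O(1)$. If neither factor is conjugated, the interacting cubes are nearly opposite, and we get $O(N^{-1/2})$ again.

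\smallskip\noindent\underline{Case 1: the second form, or the first form with $N_3\le2^{-5}N_2$.}
Here $M\sim N^2$ and $B\lesssim N^{-1/2}$. So \eqref{nonres} gives $N^{-9/8}\K^{15/32}$. This suffices, because $(N_3/(N_1N_2))^{1/2}\gtrsim N^{-1}$.

\smallskip\noindent\underline{Case 2: the first form with $N_3>2^{-5}N_2$.}
We may take $N_1=1$ and $N_2=N\sim N_3$. We need the bound $N^{-1/200}\K^{79/160}$. Split $u_1$ and $u_2$ into $O(1)$ pieces with frequencies in sectors of the form \eqref{sectors}. If the centers satisfy $|\omega_1\cdot\omega_2|>\frac1{10}$, then \eqref{nonres} applies with $M\sim N$ and $B\lesssim1$. Otherwise Proposition \ref{prop:res} applies.
\end{proof}

\subsection{Proof of Proposition \ref{prop:bil}}
Fix $2<p<160/79$ and let $q=p'$. Set
\[
a_N=\|P_Nu\|_{\Va^p\Hc},\qquad b_N=\|P_Nv\|_{\Va^p\Hc}.
\]
By duality, the $\Va^qL^2$ norm of $P_{N_3}\D(P_{N_1}u\,P_{N_2}v)$ is controlled by the pairings of $P_{N_1}u\,P_{N_2}v$ with finite sums
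\[
w=\sum_k\one_{[t_k,t_{k+1})}e^{it\Delta}P_{N_3}h_k,\qquad\sum_k\|h_k\|_{L^2}^p\le1 .
\]
Grouping the $h_k$ by size, we write $w=\sum_n2^{-n}w_n$, where $w_n$ is a step wave with $O(2^{pn})$ steps. Decompose $P_{N_1}u$ and $P_{N_2}v$ by Lemma \ref{lem:step}, and apply Proposition \ref{prop:tri}. The three resulting series converge because $79p/160<1$. We get
\[
\|P_{N_3}\D(P_{N_1}u\,P_{N_2}v)\|_{\Va^q\Hc}\lesssim\Big(\frac{N_{\min}}{N_{\max}}\Big)^{1/200}a_{N_1}b_{N_2}.
\]
Since $q\le2$, we have $\|z\|_{\Va^q\Hc}^q\lesssim\sum_N\|P_Nz\|_{\Va^q\Hc}^q$. By the inequalities of Young and H\"older, the series $\sum_{N_1,N_2}\D(P_{N_1}u\,P_{N_2}v)$ converges in $\Va^q\Hc$, with norm
\[
\lesssim\|a\|_{\ell^{2q}}\|b\|_{\ell^{2q}}\le\|a\|_{\ell^p}\|b\|_{\ell^p}\lesssim\|u\|_X\|v\|_X .
\]
Here we used $p\le2q$ and \eqref{emb}. The sum is continuous in time, and \eqref{emb} also bounds its $\M$ norm.

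It remains to identify the sum. We have $\sum_{1/n\le N\le n}P_Nu\to u$ in $L^2_{\mathrm{loc}}$ as $n\to\infty$. Indeed, the low frequencies tend to zero uniformly by Bernstein's inequality, and the cutoff at frequency $n$ is an approximate identity acting on a function in $\M$. The same holds for $v$, so the sum solves the equation with source $uv$. The proof for $\bar u\bar v$ is the same, with the second form of Proposition \ref{prop:tri}. \qed

\section{Admissible potentials}\label{sec:pot}

We prove Theorem \ref{thm:adm}. Openness follows from $\|V\D\|_{\N\to\N}\lesssim\|V\|_\Y$. Under (i), \eqref{kernel} gives $\|V\D\|_{\N\to\N}<1$. The threshold in (i) is the one familiar from \cite{RS}.

For the other cases we factor the potential as in \cite{K}. Let $|V|\le\sum c_j\one_{B_j}$, where $B_j$ has radius $r_j$ and $S=\sum c_jr_j^2<\infty$. Put
\[
w_1^2=\sum_jc_jr_j\one_{B_j},\qquad w_2^2=\sum_jc_jr_j^{-1}\one_{B_j}.
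\]
Then $V=w_2\theta w_1$ with $|\theta|\le1$, and
\begin{equation}\label{weights}
\|w_1u\|_{L^2_{t,x}}\le S^{1/2}\|u\|_\M,\qquad\|w_2g\|_\N\lesssim S^{1/2}\|g\|_{L^2_{t,x}} .
\end{equation}
For bounded operators, $I-AB$ is invertible if and only if $I-BA$ is. So $V$ is admissible if and only if $I-\theta w_1\D w_2$ is invertible on $L^2([0,\infty)\times\R^3)$. By \eqref{weights}, truncating the sums that define $w_1,w_2$ changes this operator by little in norm.

\subsection{Time-independent potentials}
Assume (ii). The Laplace transform identifies $L^2([0,\infty)\times\R^3)$ with the $L^2$-valued Hardy space of the upper half-plane. Our operator becomes multiplication by $I+\theta w_1R_0(z)w_2$.

We have $\sup_y\int w_1^2|x-y|^{-2}dx\lesssim S$ and $\int w_2^2\lesssim S$. So $w_1R_0(z)w_2$ is Hilbert--Schmidt with norm $O(S)$. It is continuous on $\im z\ge0$ and holomorphic inside. Its operator norm tends to zero as $|z|\to\infty$: for bounded, compactly supported weights this is the high energy resolvent estimate \cite{A}, and the general case follows by truncation.

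If $g+\theta w_1R_0(z)w_2g=0$, then $\psi=-R_0(z)w_2g$ satisfies $V\psi=w_2g\in L^1$ and $\psi+R_0(z)V\psi=0$. By (ii), $\psi=0$, and so $g=\theta w_1\psi=0$. By the Fredholm alternative, $(I+\theta w_1R_0(z)w_2)^{-1}$ exists for $\im z\ge0$. It is bounded and holomorphic, so it acts on the Hardy space. Hence $V$ is admissible.

\subsection{Changes on a bounded time interval}
Assume (iii). By openness, $V'=V_\infty+\one_{t\ge T}(V-V_\infty)$ is admissible for large $T$. Choose the weights for a common majorant of $V$ and $V'$.

For bounded weights, the norm of $w_1\D w_2$ on $L^2(I\times\R^3)$ is $O(|I|)$. By truncation, it is less than $\frac12$ on all sufficiently short intervals $I$. Split $[0,\infty)$ into $[T,\infty)$ and finitely many such intervals. By causality, the operators $I-\theta w_1\D w_2$ associated with $V$ and $V'$ are block triangular. Their diagonal blocks before time $T$ are invertible, and their last blocks coincide. So $V$ is admissible. \qed

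\section{The nonlinearity $|u|^2$}\label{sec:blow}

We prove Theorem \ref{thm:blow}. Replacing $u$ by $\bar\gamma u$, we may take $\gamma=1$. Under our hypotheses, $\|e^{it(\Delta-V)}\|_{L^1\to L^\infty}\lesssim|t|^{-3/2}$ by \cite{GS}, so the Strichartz estimates hold globally in time. The usual contraction in $L^4_tL^3_x$ shows that a solution exists around any time $t_0$, with
\begin{equation}\label{lwp}
\|u(t)\|_{L^2}\le C\|u(t_0)\|_{L^2}\qquad\text{for }|t-t_0|\le c\|u(t_0)\|_{L^2}^{-4}.
\end{equation}
So it is enough to assume that $u$ is global and prove that $u_0=0$. Set $F=|u|^2$ and $Q_\rho=[0,\rho^2]\times B(0,\rho)$. Constants may depend on $u_0$ and $V$.

\subsection{Test functions}
We need a function $h$ with
\[
(-\Delta+V)h=0,\qquad h\sim1,\qquad|\nabla h|\lesssim\langle x\rangle^{-2}.
\]
If $V=0$ take $h=1$. In general, $R_0(0)V$ is compact on $L^\infty$. The operator $I+R_0(0)V$ is injective there, since zero is neither an eigenvalue nor a resonance. Let $h=(I+R_0(0)V)^{-1}1$. The bound on $\nabla h$ and the limit $h\to1$ at infinity follow from the kernel of $R_0(0)$. The negative part of $h$ has compact support and annihilates the quadratic form of the nonnegative operator $-\Delta+V$, so it vanishes. Harnack's inequality then gives $h>0$.

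For smooth $\Theta$ decaying rapidly in $x$, the equation gives
\begin{equation}\label{test}
i\frac d{dt}\langle u,h\Theta\rangle=\langle F,h\Theta\rangle-\big\langle u,\ h(i\partial_t+\Delta)\Theta+2\nabla h\cdot\nabla\Theta\big\rangle .
\end{equation}
We will use the free Gaussians
\[
\Psi_\lambda(t,x)=\lambda^2(\lambda^2+it)^{-3/2}\exp\Big(-\frac{|x|^2}{4(\lambda^2+it)}\Big),\qquad\lambda\ge1,
\]
which satisfy $\|\Psi_\lambda(t)\|_{L^2}^2=c\lambda$. We also use their superpositions
\[
\Phi_\lambda=\int_\lambda^\infty\Psi_\mu\frac{d\mu}\mu=\frac{\sqrt\pi}{|x|}\erf\Big(\frac{|x|}{2\sqrt{\lambda^2+it}}\Big).
\]

\begin{lemma}\label{lem:pos}
For $t\ge0$ we have $\re\Phi_\lambda\sim|\Phi_\lambda|\sim(\lambda+\sqrt t+|x|)^{-1}$.
\end{lemma}

\begin{proof}
It suffices to show that $\re\erf w\sim|\erf w|\sim\min(|w|,1)$ in the sector $|\arg w|\le\pi/4$. There
\[
\erf w=\frac2\pi\int_0^\infty\frac{1-e^{-w^2(1+s^2)}}{1+s^2}\,ds,
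\]
as one checks by differentiation and continuity. So $\re\erf w>0$ for $w\ne0$. Moreover $\erf w=2w/\sqrt\pi+O(|w|^3)$ near $0$, and $\erf w\to1$ uniformly as $w\to\infty$ in the sector.
\end{proof}

\subsection{The radiation}
Define, for $\rho\ge1$,
\[
G(\rho)=\frac1\rho\int_0^{\rho^2}\!\!\int Fe^{-|x|^2/\rho^2}dxdt,\qquad G^*(\rho)=\sum_{k\ge0}2^{-k/2}G(2^k\rho).
\]

\begin{lemma}\label{lem:upper}
We have $\int_{Q_\rho}F\lesssim\rho$ for $\rho\ge1$. Hence $G$ and $G^*$ are bounded.
\end{lemma}

\begin{proof}
This is the usual test function argument, as in \cite{II}. Let $0\le\eta\le1$ be smooth, compactly supported and equal to $1$ on $Q_1$, and take $\Theta=\eta(t/\rho^2,x/\rho)^4$ with $\eta$ a product of cutoffs in $t$ and $x$. The function paired with $u$ on the right of \eqref{test} is $O(\rho^{-2}\Theta^{1/2})$, on a set of measure $O(\rho^5)$. Integrating in time gives
\[
\iint F\Theta\lesssim\|u_0\|_{L^1}+\rho^{1/2}\Big(\iint F\Theta\Big)^{1/2}.\qedhere
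\]
\end{proof}

\begin{lemma}\label{lem:rad}
For $\lambda\ge1$ the limit $A(\lambda)=\lim_{t\to\infty}\langle u(t),h\Psi_\lambda(t)\rangle$ exists, and
\begin{gather}
A(\lambda)=-i\iint hF\overline{\Psi_\lambda}+O(\lambda^{-1}),\label{rad}\\
\int_{Q_\rho^c}F|\Psi_\lambda|\lesssim(\lambda/\rho)^{1/2}G^*(\rho)\qquad(\rho\ge\lambda),\label{tail}\\
\int_1^\infty|A(\lambda)|^2\frac{d\lambda}\lambda\lesssim\liminf_{\rho\to\infty}G(\rho).\label{lower}
\end{gather}
\end{lemma}

\begin{proof}
Let $d=1+t/\lambda^2+|x|/\lambda$. Then $d\ge\rho/\lambda$ outside $Q_\rho$ if $\rho\ge\lambda$. From the formula for $\Psi_\lambda$,
\[
|\Psi_\lambda|\lesssim\lambda^{-1}d^{-3/2},\qquad E_\lambda:=|\nabla h\cdot\nabla\Psi_\lambda|\lesssim\lambda^{-3}|x|^{-1}d^{-5/2}.
\]
Summing the first bound over the shells $Q_{2^{k+1}\rho}\setminus Q_{2^k\rho}$ gives \eqref{tail}. In particular $F\Psi_\lambda$ is integrable.

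The second bound gives $\|E_\lambda\|_{L^2}\lesssim\lambda^{-3/2}$ and $\|E_\lambda\|_{L^2(Q_\rho^c)}\lesssim\rho^{-3/2}$. Lemma \ref{lem:upper} says that $\|u\|_{L^2(Q_\rho)}\lesssim\rho^{1/2}$. Summing over shells, we find $\iint|u|E_\lambda\lesssim\lambda^{-1}$. Also $|\langle u_0,h\Psi_\lambda(0)\rangle|\lesssim\lambda^{-1}\|u_0\|_{L^1}$. Now \eqref{test} with $\Theta=\Psi_\lambda$ proves the existence of the limit and \eqref{rad}.

For \eqref{lower}, let $1\le\lambda\le\rho/4$ and $t=\lambda\rho/4$. At this time $|\Psi_\lambda|^2$ is a multiple of $e^{-b|x|^2}$ with $b=\lambda^2/(2\lambda^4+2t^2)\ge4/\rho^2$. Therefore $\int|\Psi_\lambda|^2e^{|x|^2/\rho^2}dx\lesssim\lambda$, and
\[
|\langle u(t),h\Psi_\lambda(t)\rangle|^2\lesssim\lambda\int F(t,x)e^{-|x|^2/\rho^2}dx .
\]
Integrate against $d\lambda/\lambda$. Since $d\lambda=4\,dt/\rho$, we get
\[
\int_1^{\rho/4}\big|\big\langle u(\tfrac{\lambda\rho}4),h\Psi_\lambda(\tfrac{\lambda\rho}4)\big\rangle\big|^2\frac{d\lambda}\lambda\lesssim G(\rho).
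\]
Let $\rho\to\infty$ and apply Fatou's lemma.
\end{proof}

\subsection{Conclusion}
Let $1\le\lambda\le\rho$. Integrate \eqref{rad} over $[\lambda,\rho]$ against $d\mu/\mu$ and take imaginary parts:
\[
\iint hF\re(\Phi_\lambda-\Phi_\rho)\le\int_\lambda^\rho|A(\mu)|\frac{d\mu}\mu+\frac C\lambda .
\]
By \eqref{tail}, the part of the left-hand side outside $Q_\rho$ is $O(G^*(\rho))$. The contribution of $\Phi_\rho$ inside $Q_\rho$ is $O(G(\rho))$. Lemma \ref{lem:pos} now yields
\begin{equation}\label{key}
\int_{Q_\rho}\frac F{\lambda+\sqrt t+|x|}\lesssim\frac1\lambda+\int_\lambda^\rho|A(\mu)|\frac{d\mu}\mu+G^*(\rho).
\end{equation}

We first show that $A=0$. By Fubini's theorem,
\[
\int_1^\rho G(r)\frac{dr}r=\int_0^{\rho^2}\!\!\int F\int_{\max(1,\sqrt t)}^\rho e^{-|x|^2/r^2}\frac{dr}{r^2}\,dxdt\lesssim\int_{Q_\rho}\frac F{1+\sqrt t+|x|}+G(\rho).
\]
By \eqref{lower} and Lemma \ref{lem:upper}, $A\in L^2(d\mu/\mu)$. So \eqref{key} with $\lambda=1$ and the Cauchy--Schwarz inequality give
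\[
\int_1^\rho G(r)\frac{dr}r\lesssim1+(\log\rho)^{1/2}.
\]
This forces $\liminf_{\rho\to\infty}G(\rho)=0$. By \eqref{lower}, $A=0$ almost everywhere.

Now \eqref{key} shows that $F/(1+\sqrt t+|x|)$ is integrable. By dominated convergence $G(\rho)\to0$, and so $G^*(\rho)\to0$. Letting $\rho\to\infty$ in \eqref{key} gives
\[
\iint\frac{\lambda F}{\lambda+\sqrt t+|x|}\lesssim1\qquad\text{for all }\lambda\ge1 .
\]
Letting $\lambda\to\infty$, we find $\int_0^\infty\|u(t)\|_{L^2}^2dt<\infty$. So there are times $t_n\to\infty$ with $t_n\|u(t_n)\|_{L^2}^2\to0$. For large $n$ we can apply \eqref{lwp} backward from $t_n$ to $0$. Hence $\|u_0\|_{L^2}\le C\|u(t_n)\|_{L^2}\to0$. \qed

\section{Optimality}\label{sec:opt}

We prove the three parts of Theorem \ref{thm:opt}.

\subsection{The data}
We compare with the quadratic heat equation through complex time; see \cite{Ma,St} for earlier uses of this relation. Let $f=e^{-|x|^2}$. Suppose that for every $z\in\mathbb C$ the solution with data $zf$ exists in $C([0,1];H^2)$. By the implicit function theorem it is an entire function of $z$. Its Taylor coefficients are
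\[
u_1=e^{it\Delta}f,\qquad u_n(t)=-it\sum_{j+k=n}\int_0^1e^{i(1-s)t\Delta}(u_ju_k)(st)\,ds,
\]
and so $\|u_n\|_{C([0,1];H^2)}^{1/n}\to0$.

These formulas define $u_n$ on $\im t\le0$, continuously, and holomorphically inside. By induction, $\|u_n(t)\|_{H^2}\le C^n$ for $|t|\le1$. Apply the two-constants theorem to $u_n(t,0)$ on the lower half of the unit disc. It gives $|u_n(-i/2,0)|^{1/n}\to0$.

On the other hand, $v_n(\tau)=(-1)^{n-1}u_n(-i\tau)$ satisfies
\[
v_n(\tau)=\sum_{j+k=n}\int_0^\tau e^{(\tau-s)\Delta}(v_jv_k)(s)\,ds .
\]
Jensen's inequality and induction give $v_n(\tau)\ge\tau^{n-1}(e^{\tau\Delta}f)^n$, a contradiction. So some $zf$ leads to blow-up. The rescaled data $L^2zf(Lx)$ also lead to blow-up, and their $\dot H^s$ norm is a constant times $L^{s+1/2}$. This proves (i).

\subsection{The potential}
Bounded, compactly supported potentials are admissible by Theorem \ref{thm:adm}(iii). Suppose that (ii) fails for some $C$. Letting the data tend to zero in \eqref{fix}, we get
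\[
\sup_t\|(I-z\D V)^{-1}e^{it\Delta}f\|_{\Hc}\le C\|f\|_{\Hc}
\]
for all such $V$ with $|V|\le W(|x|)$ and all $|z|\le1$. By Cauchy's estimate in $z$, the same bound holds for $\D(Ve^{it\Delta}f)$. Pair this with $e^{it\Delta}g$ and optimize over $V$:
\[
\int_0^\infty\!\!\int W(|x|)\,|e^{it\Delta}f|\,|e^{it\Delta}g|\,dxdt\le C\|f\|_{\Hc}\|g\|_{\dot H^{1/2}}.
\]
We deduce that $\int_0^1rW\,dr\lesssim C$. By scaling, this gives $\int_0^\infty rW\,dr\lesssim C$, a contradiction.

By monotone convergence we may assume that $W$ is bounded. Take a fixed Gaussian $g$ with $|e^{it\Delta}g|\ge1$ on $Q_1$. Take $b\in C_c^\infty(\R)$ with $|\int e^{-2its}b(s)\,ds|\ge1$ for $0\le t\le1$. For large $k$ define the radial function $f_k$ by
\[
e^{it\Delta}f_k(x)=\frac1{|x|}\int e^{-it(k+s/k)^2}\sin\big((k+s/k)|x|\big)\,b(s)\,ds .
\]
By Plancherel's theorem for the sine transform, $\|f_k\|_{\Hc}\sim1$. Also $|x||e^{it\Delta}f_k|\ge|\sin(k|x|)|-o(1)$ uniformly on $Q_1$. Since $|\sin kr|$ converges weakly to $2/\pi$, the claim follows as $k\to\infty$.

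\subsection{The nonlinearity}
Part (iii) is an analogue, at the Strauss exponent, of the result of \cite{MS}. Let $u\in X$ solve \eqref{NLS}. By Lemma \ref{lem:lin} and Proposition \ref{prop:bil},
\[
z=\gamma^{-1}\big(u-e^{it\Delta}u_0-\D(Vu+\alpha u^2+\beta\bar u^2)\big)
\]
belongs to $X$. It solves $i\partial_tz+\Delta z=|u|^2$ with $z(0)=0$. Let $\Theta\ge0$ be a test function equal to $1$ on $Q_1$, and let $g=(i\partial_t+\Delta)\Theta$. Testing against $\Theta(t/\rho^2,x/\rho)$ gives
\[
\frac1\rho\int_{Q_\rho}|u|^2\le\int_0^\infty\big|\big\langle z(\rho^2s),\rho^{-1}g(s,\cdot/\rho)\big\rangle\big|\,ds .
\]
The functions $\rho^{-1}g(s,\cdot/\rho)$ are bounded in $\dot H^{1/2}$ and concentrate at frequency zero as $\rho\to\infty$. The profile of $z$ has precompact range in $\Hc$. So the right-hand side tends to zero.

Suppose that $u_+\ne0$. Choose $\psi_0$ with $\hat\psi_0\in C_c^\infty$ and $\langle u_+,\psi_0\rangle=1$. Then $\langle u(t),e^{it\Delta}\psi_0\rangle\to1$. For a suitable $C$, the function $e^{it\Delta}\psi_0$ and its derivatives decay faster than any power of $t+|x|$ in the region $|x|\ge Ct$. Hence $\int_{|x|\le2Ct}|u(t)|^2dx\gtrsim1$ for large $t$. Integrating over $t\le\rho/(2C)$ gives $\int_{Q_\rho}|u|^2\gtrsim\rho$ for large $\rho$, a contradiction. \qed

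\end{document}
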